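\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\newcommand{\proofof}[1]{\medskip\noindent{\bf Proof of Theorem \ref{#1}:}}

\title{Universal sampling by model sets with arbitrary windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A discrete set is called universal if it solves the sampling and interpolation problems for disconnected spectra up to Landau's density limit. Matei and Meyer proved that a model set is universal when its window is an interval. We prove that every Jordan measurable window gives a universal set, provided that the physical or the internal space is one-dimensional. In the remaining dimensions this holds for a residual set of lattices, but not for all of them. We also obtain a sharp uncertainty principle for arbitrary measurable periodic sets with incommensurable periods. The main step is to count the zeros of a determinant whose spectrum lies in a single interval.
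\end{abstract}

\section{Introduction and the main results}\label{sec:intro}

Suppose that we wish to recover a band-limited function from its values on a discrete set, and that we know the measure of its spectrum but not its shape. Which sets can we use? This question was raised by Olevskii and Ulanovskii \cite{OU}, and it has led to a close connection between sampling theory and quasicrystals.

We begin with the classical facts. We write $e(t)=\exp(2\pi i t)$ and $\hat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. The spectrum of a tempered distribution is the support of its Fourier transform. For a bounded measurable set $K\subset\R^d$, let $PW_K$ be the space of $f\in L^2(\R^d)$ such that $\hat f=0$ outside $K$. A uniformly discrete set $\Lambda\subset \R^d$ is a \emph{sampling set} for $K$ if
\[
\|f\|_2^2\le C\sum_{\lambda\in\Lambda}|f(\lambda)|^2,\qquad f\in PW_K .
\]
It is an \emph{interpolation set} for $K$ if all finitely supported sequences $c$ satisfy
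\begin{equation}\label{interp}
\sum_{\lambda\in\Lambda}|c_\lambda|^2\le C\int_K\Big|\sum_{\lambda\in\Lambda}c_\lambda e(-\lambda\cdot\xi)\Big|^2d\xi .
\end{equation}
Equivalently, every sequence in $\ell^2(\Lambda)$ is the restriction of a function in $PW_K$. The upper and lower densities $D^+(\Lambda)$ and $D^-(\Lambda)$ are the limits, as $R\to\infty$, of the largest and the smallest value of $R^{-d}\#(\Lambda\cap Q)$ over cubes $Q$ of side $R$. When they agree, we write $D(\Lambda)$.

\begin{theorem}[{\bf Landau; Beurling and Kahane}, see \cite{Landau,OUbook}]\label{thm_classical}
A sampling set for $K$ satisfies $D^-(\Lambda)\ge|K|$, and an interpolation set satisfies $D^+(\Lambda)\le|K|$. If $d=1$ and $K$ is an interval, then the corresponding strict inequalities are sufficient.
\end{theorem}

Density is not sufficient even for two intervals: $\Z$ is not a sampling set for $[0,\eta]\cup[1,1+\eta]$, however small $\eta$ is. It was therefore a surprise when Olevskii and Ulanovskii \cite{OU} constructed sets of the following kind.

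\begin{definition}
A uniformly discrete set $\Lambda$ with density $D(\Lambda)>0$ is \emph{universal} if
\begin{itemize}
\item[(S)] it is a sampling set for every compact $K$ with $|K|<D(\Lambda)$;
\item[(I)] it is an interpolation set for every bounded open $K$ with $|K|>D(\Lambda)$.
\end{itemize}
\end{definition}

Let $\Gamma$ be a lattice of covolume $v$ in the product $\R^d\times\R^m$ of the physical and the internal space. We write its points as $\gamma=(\gamma_1,\gamma_2)$. We call $\Gamma$ \emph{admissible} if both maps $\gamma\mapsto\gamma_1$ and $\gamma\mapsto\gamma_2$ are injective and have dense images. For such a lattice and a bounded Jordan measurable set $W\subset\R^m$, the set
\[
\Lambda(W)=\{\gamma_1:\ \gamma\in\Gamma,\ \gamma_2\in W\}
\]
is uniformly discrete and has density $|W|/v$, see \cite[Chapter 7]{BG}. If $|W|>0$, it is called the \emph{model set} with \emph{window} $W$.

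Matei and Meyer \cite{MM} proved that $\Lambda(W)$ is universal when $m=1$ and $W$ is an interval. They pass to a dual model set, for which $W$ plays the part of the spectrum, and then apply Theorem \ref{thm_classical}. This is why their window has to be an interval. Such windows were later studied at the critical density \cite{KL,GL} and in locally compact groups \cite{AACM}. For general windows, the best result we know is due to Richard and Schumacher \cite{RS}, and it requires the density to be sufficiently far from $|K|$. To our knowledge, universality has been open even for $d=m=1$ and a general window made of two intervals. Our first main result removes the restriction on the window.

\begin{theorem}\label{thm_main1}
${}$
\begin{itemize}
\item[(i)] If $d=1$ or $m=1$, then every model set is universal.
\item[(ii)] For any $d$ and $m$ there is a residual set of lattices all of whose model sets are universal.
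\item[(iii)] If $d\ge2$ and $m\ge2$, then there is an admissible lattice none of whose model sets is universal.
\end{itemize}
\end{theorem}

Thus item (i) covers exactly the dimensions in which such a statement can hold. It allows fractal windows with boundary of measure zero, such as the Rauzy fractal. We do not determine which lattices are exceptional when $d,m\ge2$.

On the line we use only one feature of model sets, namely that they almost coincide with many of their translates.

\begin{definition}
Let $\Lambda\subset\R$ be uniformly discrete and $\eps\ge0$. A number $t$ is an \emph{$\eps$-period} of $\Lambda$ if $D^+(\Lambda\setminus(\Lambda+t))\le\eps$ and $D^+(\Lambda\setminus(\Lambda-t))\le\eps$. We denote by $G_\eps$ the group generated by the $\eps$-periods.
\end{definition}

For example, if $\Lambda=\Z$, then $G_\eps=\Z$ for $\eps<1$ and $G_1=\R$. If $\Lambda$ consists of a block of consecutive integers repeated with period $q$, then $1$ is a $1/q$-period. The next theorem extends the second half of Theorem \ref{thm_classical} to several intervals.

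\begin{theorem}\label{thm_main2}
Let $\Lambda\subset\R$ be uniformly discrete, let $\eps\ge0$, and let $K$ be a union of $M$ disjoint compact intervals of positive length.
\begin{itemize}
\item[(i)] If $|K|<D^-(\Lambda)-(M-1)\eps$ and $G_\eps$ contains a number $h$ with $0<h<1/\diam K$, then $\Lambda$ is a sampling set for $K$.
\item[(ii)] If $|K|>D^+(\Lambda)+(M-1)\eps$ and $G_\eps$ is dense in $\R$, then $\Lambda$ is an interpolation set for $K$.
\end{itemize}
\end{theorem}

The factor $M-1$ is optimal in both items, see Remark \ref{rem_sharp}.

Our last result is an uncertainty principle. Tao \cite{Tao} proved that a non-zero vector of prime length $p$ and its discrete Fourier transform (DFT) have at least $p+1$ non-zero entries between them. On the line, primality is replaced by irrationality. For a measurable periodic set $X\subset\R$, let $\delta(X)$ be the fraction of a period that it occupies.

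\begin{theorem}\label{thm_main3}
Let $X,Y\subset\R$ be measurable sets with periods $a$ and $b$, where $ab$ is irrational. There is a non-zero $f\in L^2(\R)$ such that $f=0$ outside $X$ and $\hat f=0$ outside $Y$ if and only if
\[
\delta(X)+\delta(Y)>1 .
\]
If $X$ and $Y$ are closed and $\delta(X)+\delta(Y)<1$, then for all $f\in L^2(\R)$
\begin{equation}\label{strong}
\|f\|_2\le C\big(\|f\|_{L^2(\R\setminus X)}+\|\hat f\|_{L^2(\R\setminus Y)}\big).
\end{equation}
\end{theorem}

When $ab$ is rational, smoothed Dirac combs give such functions $f$ with $\delta(X)$ and $\delta(Y)$ arbitrarily small.

The proofs share a zero count, and the term width, with the work of Kuznetsov and Kwa\'snicki \cite{KK} on eigenvectors of the DFT. They measure localization by the \emph{width} of a vector, that is, by the size of a single interval containing its support. A vector whose DFT has a given width is a trigonometric polynomial of that degree. Widths therefore add under multiplication, and they give a sharp bound on the number of zeros. This is how the transforms of the Gaussian-type products in \cite{KK} are identified.

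We use the same two facts. The width of a function takes no account of gaps in its spectrum. However, if we split the function into pieces, one for each interval of $K$, then the product of the pieces has width $|K|$. A determinant of translates of the pieces is a sum of such products, and it retains most zeros of the function if we translate by $\eps$-periods.

Determinants of translates were used to count zeros by Halburd, Korhonen and Tohge \cite{HKT} in Nevanlinna theory and by Guruswami and Kopparty \cite{GK} in coding theory. Our proof that the determinant is non-zero resembles Shidlovskii's lemma in transcendence theory. The compactness argument in Lemma \ref{lem_compact} goes back to Beurling (see \cite{OUbook}), and the duality in Lemma \ref{lem_dual} is that of Matei and Meyer. We include proofs of both.

Section \ref{sec_det} develops the determinant argument, and Section \ref{sec_line} deduces Theorem \ref{thm_main2} from it. Theorem \ref{thm_main1} is proved in Section \ref{sec_higher}, and Theorem \ref{thm_main3} in Section \ref{sec_periodic}.

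\section{Counting the zeros of a determinant}\label{sec_det}

The method is easiest to see for the DFT. The following statement is not needed later, and its proof is a version of the folded Wronskian count of \cite{GK}.

\begin{proposition}\label{prop_finite}
Let $X$ and $Y$ be unions of $L$ and $M$ disjoint cyclic intervals in $\Z/N\Z$. If a non-zero vector is supported in $X$ and its DFT is supported in $Y$, then
\[
|X|+|Y|\ge N+1-(L-1)(M-1).
\]
\end{proposition}

\begin{proof}
Let $\zeta=e(1/N)$. Write the $j$-th entry of the vector as $\sum_l F_l(\zeta^j)$, where the exponents of the Laurent polynomial $F_l$ lie in an interval of integers representing the $l$-th interval of $Y$. We may discard the intervals with $F_l=0$, since this only strengthens the claim. Put $\Delta(z)=\det\big(F_l(\zeta^rz)\big)$, where $1\le l\le M$ and $0\le r<M$.

The lowest exponents of the $F_l$ are distinct modulo $N$. Hence the lowest coefficient of $\Delta$ is a non-zero multiple of a non-zero Vandermonde determinant. The exponents of $\Delta$ differ by at most $|Y|-M$, so $\Delta$ has at most $|Y|-M$ non-zero roots. On the other hand, $\Delta(\zeta^j)=0$ whenever none of $j,\dots,j+M-1$ is in $X$, because the columns then add up to zero. There are at least $N-|X|-L(M-1)$ such $j$. Comparing the two counts gives the result.
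\end{proof}

For $L=M=1$ and odd $N$, equality is attained by the Gaussian-type vectors of \cite{KK}. Treating each point as an interval gives the inequality $|X||Y|\ge N$ of Donoho and Stark \cite{DS}.

On the line we need a notion of width that covers both functions with bounded spectrum and measures with a spectral gap.

\begin{definition}
For real $\alpha$ and $\beta$, let $\E(\alpha,\beta)$ be the space of meromorphic functions $F$ on $\C$ which have only real poles and satisfy, for some $C$ and $k\ge 0$,
\[
|F(x+iy)|\le C(1+|y|^{-k})\times
\begin{cases} \exp(-2\pi\alpha y), & y>0,\\ \exp(-2\pi\beta y), & y<0.\end{cases}
\]
We call $\beta-\alpha$ the \emph{width} of this space. It may be negative.
\end{definition}

A bounded function with spectrum in $[\alpha,\beta]$ extends to an entire function in $\E(\alpha,\beta)$. The spaces $\E(\alpha,\beta)$ are invariant under real translations, and their parameters add under multiplication. Consequently, if $F_l\in\E(\alpha_l,\beta_l)$ and $\tau_1,\dots,\tau_M$ are real, then
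\begin{equation}\label{def_Delta}
\Delta(z):=\det\big(F_l(z+\tau_r)\big)_{r,l=1}^M\quad\text{belongs to}\quad\E\Big(\sum_l\alpha_l,\sum_l\beta_l\Big).
\end{equation}

\begin{lemma}\label{lem_jensen}
Let $F\in\E(\alpha,\beta)$ be non-zero. Suppose that $F$ vanishes on $Z_0\subset\R$, and that its poles are simple and lie in a set $Z_\infty\subset\R$ of finite upper density. Then
\[
D^-(Z_0)-D^+(Z_\infty)\le\beta-\alpha .
\]
\end{lemma}

\begin{proof}
Let $n_0(t)$ and $n_\infty(t)$ count the zeros and poles of $F$ in $|z|\le t$. By Jensen's formula and the growth condition, as $R\to\infty$,
\[
\int_1^R\frac{n_0(t)-n_\infty(t)}{t}\,dt=\frac1{2\pi}\int_0^{2\pi}\log|F(Re^{i\vartheta})|\,d\vartheta+O(1)\le2(\beta-\alpha)R+O(1).
\]
It remains to use $n_0(t)\ge2D^-(Z_0)t-o(t)$ and $n_\infty(t)\le2D^+(Z_\infty)t+o(t)$.
\end{proof}

Let $T=-T$ be a set of real numbers. We call $\tau_1,\dots,\tau_s$ a \emph{$T$-chain} if $\tau_1=0$ and each later term differs from some earlier term by an element of $T$. The next lemma replaces the Vandermonde determinant in Proposition \ref{prop_finite}.

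\begin{lemma}\label{lem_chain}
Let $F_1,\dots,F_M$ be meromorphic functions with only real poles, and let $G$ be the group generated by $T$. Suppose that no non-trivial linear combination of the $F_l$ vanishes on a coset $z_0+G$ with $z_0\notin\R$. Then there is a $T$-chain $\tau_1,\dots,\tau_M$ for which the determinant \eqref{def_Delta} is not identically zero.
\end{lemma}

\begin{proof}
We regard $\mathbf F=(F_1,\dots,F_M)$ as a non-zero vector over the field $\mathcal M$ of meromorphic functions. Choose a longest $T$-chain $\tau_1,\dots,\tau_s$ such that the vectors $\mathbf F(\cdot+\tau_r)$ are linearly independent over $\mathcal M$. Let $V$ be their span.

By maximality, $\mathbf F(\cdot+\tau_r+t)\in V$ for all $r$ and all $t\in T$. Translation by $t$ is an automorphism of $\mathcal M$, so it maps $V$ into itself. Hence $\mathbf F(\cdot+g)\in V$ for every $g\in G$.

If $s<M$, there is a non-zero $\mathbf b\in\mathcal M^M$ which annihilates $V$. Pick $z_0\notin\R$ at which $\mathbf b$ is finite and non-zero. Then $\sum_l b_l(z_0)F_l(z_0+g)=0$ for all $g\in G$, contrary to the assumption. Therefore $s=M$.
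\end{proof}

For a uniformly discrete set $\Lambda\subset\R^d$, we say that $\Lambda'$ is a \emph{weak limit of translates} of $\Lambda$ if the counting measures of some translates $\Lambda-x_n$ converge vaguely to that of $\Lambda'$. Every sequence of translates has a convergent subsequence, and the limit is uniformly discrete.

\begin{lemma}\label{lem_density}
Let $T$ be the set of $\eps$-periods of $\Lambda\subset\R$, let $\tau_1,\dots,\tau_M$ be a $T$-chain, and let $\Lambda'$ be a weak limit of translates of $\Lambda$. Then
\begin{align*}
D^-\Big(\bigcap_r(\Lambda'-\tau_r)\Big)&\ge D^-(\Lambda)-(M-1)\eps,\\
D^+\Big(\bigcup_r(\Lambda'-\tau_r)\Big)&\le D^+(\Lambda)+(M-1)\eps .
\end{align*}
\end{lemma}

\begin{proof}
First let $\Lambda'=\Lambda$, and add the terms of the chain one at a time. The term $\tau_r=\tau_{r'}+t$ removes from the intersection a subset of $(\Lambda\setminus(\Lambda-t))-\tau_{r'}$. It adds to the union a subset of $(\Lambda\setminus(\Lambda+t))-\tau_r$. Both sets have upper density at most $\eps$, which proves the two bounds.

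Now let $\Lambda-x_n\to\Lambda'$, and denote by $Z$ and $U$ the intersection and the union formed from $\Lambda$. The set $Z$ is uniformly discrete, and all limit points of the sets $Z-x_n$ belong to $\bigcap_r(\Lambda'-\tau_r)$. So if $Z$ has at least $k$ points in every closed interval of length $R$, the same is true of this intersection. Similarly, any $k$ distinct points of $\bigcup_r(\Lambda'-\tau_r)$ in an interval of length $R$ are limits of $k$ distinct points of $U-x_n$, which eventually lie in an interval of length $R+1$. Both bounds therefore pass to $\Lambda'$.
\end{proof}

We can now prove the uniqueness result on which the paper rests.

\begin{proposition}\label{prop_unique}
Let $\Lambda'$ be a weak limit of translates of $\Lambda$.
\begin{itemize}
\item[(i)] Under the assumptions of Theorem \ref{thm_main2}(i), a bounded function $f$ with spectrum in $K$ which vanishes on $\Lambda'$ is zero.
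\item[(ii)] Under the assumptions of Theorem \ref{thm_main2}(ii), a measure $\mu=\sum_{\lambda\in\Lambda'}c_\lambda\delta_\lambda$ with bounded coefficients, such that $\hat\mu=0$ in the interior of $K$, is zero.
\end{itemize}
\end{proposition}

\begin{proof}
Throughout, $T$ is the set of $\eps$-periods of $\Lambda$.

(i) Suppose that $f\ne0$. Smooth cut-offs in frequency give a decomposition $f=F_1+\dots+F_{M'}$ with $1\le M'\le M$. Here the $F_l$ are non-zero bounded functions whose spectra lie in distinct intervals of $K$. In particular, they are linearly independent.

If $F$ is a non-trivial linear combination of the $F_l$, then $F(\cdot+z_0)$ is a non-zero entire function in $\E(\min K,\max K)$. By Lemma \ref{lem_jensen} it cannot vanish on $h\Z$, because $1/h>\diam K$. Thus Lemma \ref{lem_chain} gives a $T$-chain of length $M'$ for which $\Delta\not\equiv0$.

By \eqref{def_Delta}, the entire function $\Delta$ lies in a space of width at most $|K|$. At each point of $\bigcap_r(\Lambda'-\tau_r)$ the columns of the determinant add up to zero, so $\Delta$ vanishes there. By Lemma \ref{lem_density} this set has lower density greater than $|K|$, which contradicts Lemma \ref{lem_jensen}.

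(ii) Suppose that $\mu\ne0$. We multiply $\mu$ by a Schwartz function with spectrum close to the origin which is non-zero at some atom of $\mu$, and we shrink the intervals of $K$ slightly. We may then assume that $\sum|c_\lambda|<\infty$ and that the bounded continuous function $g=\hat\mu$ vanishes on $K$.

For real $b$, consider the meromorphic function
\[
C_b(z)=\frac{i}{2\pi}\sum_{\lambda\in\Lambda'}c_\lambda\frac{e(b(z-\lambda))}{z-\lambda}.
\]
Its poles are simple, and its residues $ic_\lambda/(2\pi)$ do not depend on $b$. Termwise integration gives
\begin{equation}\label{cauchy}
C_b(z)=\int_b^\infty g(\xi)e(\xi z)\,d\xi\quad(\operatorname{Im}z>0),\qquad
C_b(z)=-\int_{-\infty}^b g(\xi)e(\xi z)\,d\xi\quad(\operatorname{Im}z<0).
\end{equation}
Hence, if $g=0$ on $[a,b]$, then $C_b\in\E(b,a)$, a space of negative width. In this case Lemma \ref{lem_jensen} gives $b-a\le D^+(\Lambda')$.

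It follows that each interval of $K$ lies in a bounded maximal interval on which $g$ vanishes. List these maximal intervals from left to right as $[a_l,b_l]$, where $1\le l\le M'$ and $M'\le M$. Put $F_l=C_{b_l}$. By maximality, $g$ does not vanish identically on any of the intervals $(b_l,b_{l+1})$, nor on $(b_{M'},\infty)$. The first formula in \eqref{cauchy} then shows that the $F_l$ are linearly independent. Since $G_\eps$ is dense, no non-trivial combination of them vanishes on a coset $z_0+G_\eps$. Lemma \ref{lem_chain} gives a $T$-chain of length $M'$ for which $\Delta\not\equiv0$.

By \eqref{def_Delta}, $\Delta$ lies in a space of width $-\sum_l(b_l-a_l)\le-|K|$. The differences $F_l-F_1$ are entire. After we subtract the first column from the others, only the first column has poles. Therefore the poles of $\Delta$ are simple and lie in $\bigcup_r(\Lambda'-\tau_r)$. Lemmas \ref{lem_jensen} and \ref{lem_density} now give $|K|\le D^+(\Lambda)+(M-1)\eps$, a contradiction.
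\end{proof}

\section{Sampling and interpolation on the line}\label{sec_line}

We first pass from uniqueness to inequalities in $L^2$.

\begin{lemma}\label{lem_compact}
Let $\Lambda\subset\R^d$ be uniformly discrete.
\begin{itemize}
\item[(i)] Let $K'$ be a compact neighbourhood of a compact set $K$. Suppose that no non-zero bounded function with spectrum in $K'$ vanishes on a weak limit of translates of $\Lambda$. Then $\Lambda$ is a sampling set for $K$.
\item[(ii)] Let $d=1$, and let $K'$ be a finite union of compact intervals in the interior of a bounded measurable set $K$. Suppose that no weak limit of translates of $\Lambda$ carries a non-zero measure $\mu$ with bounded coefficients such that $\hat\mu=0$ in the interior of $K'$. Then $\Lambda$ is an interpolation set for $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a Schwartz function $\varphi$ with $\varphi(0)=1$ and with spectrum in a sufficiently small ball around the origin. Put $\varphi_x=\varphi(\cdot-x)$.

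(i) We claim that $\|f\|_\infty\le C\sup_\Lambda|f|$ for all bounded $f$ with spectrum in $K'$. Otherwise there are such functions $f_n$ and points $x_n$ with
\[
\|f_n\|_\infty=1,\qquad |f_n(x_n)|\ge1/2,\qquad \sup_\Lambda|f_n|\to0 .
\]
The $f_n$ are equicontinuous by Bernstein's inequality. Along a subsequence, $f_n(\cdot+x_n)\to f$ locally uniformly and $\Lambda-x_n\to\Lambda'$. The limit $f$ is non-zero, has spectrum in $K'$ and vanishes on $\Lambda'$. This is a contradiction.

For $f\in PW_K$, the claim applied to $f\varphi_x$ gives
\[
|f(x)|^2\le C^2\sum_{\lambda\in\Lambda}|f(\lambda)|^2|\varphi(\lambda-x)|^2 ,
\]
and we integrate over $x$.

(ii) Choose a Schwartz function $\psi$ such that $\hat\psi$ is positive in the interior of $K'$ and zero elsewhere. We claim that $\sup|c_\lambda|\le C\|\mu*\psi\|_\infty$ for all measures $\mu=\sum_\Lambda c_\lambda\delta_\lambda$ with bounded coefficients. Otherwise, translating and passing to a subsequence as above, we obtain a non-zero measure $\mu'$ with bounded coefficients on a weak limit $\Lambda'$, with $\mu'*\psi=0$. Its Fourier transform vanishes in the interior of $K'$, a contradiction.

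Now let $c$ be finitely supported, and define $u\in L^2(\R)$ by $\hat u=1_K\hat\mu$. The Fourier transforms of $\varphi_\lambda\mu$ and $\varphi_\lambda u$ agree on $K'$. The claim applied to $\varphi_\lambda\mu$ therefore gives
\[
|c_\lambda|\le C\|(\varphi_\lambda u)*\psi\|_\infty\le C\|\psi\|_2\|\varphi_\lambda u\|_2 .
\]
Since $\sum_{\lambda}|\varphi_\lambda|^2$ is a bounded function, squaring and summing gives \eqref{interp}.
\end{proof}

\proofof{thm_main2}
The assumptions of item (i) still hold for the set $K'$ obtained by enlarging the intervals of $K$ slightly. We apply Proposition \ref{prop_unique}(i) to $K'$, and then Lemma \ref{lem_compact}(i). For item (ii) we shrink the intervals slightly and use the second items of the same two results.
\qed

\begin{remark}\label{rem_sharp}
Let $q>M\ge2$ and $\Lambda=\{0,\dots,M-2\}+q\Z$. With $\eps=1/q$ we have $1\in G_\eps$ and $D^-(\Lambda)=(M-1)\eps$. The product
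\[
\prod_{j=0}^{M-2}\big(e(x/q)-e(j/q)\big),
\]
which is of the type used in \cite{KK}, vanishes on $\Lambda$ and has $M$ frequencies. Multiplying it by a function with narrow spectrum, we see that sampling fails for a union of $M$ arbitrarily short intervals, of diameter less than $1$. So $M-1$ cannot be decreased in Theorem \ref{thm_main2}(i). For item (ii), take $\Lambda=\Z$, $\eps=1$ and $K=\bigcup_{l=1}^M[l+\eta,l+1-\eta]$. Interpolation fails, while $|K|$ is arbitrarily close to $M=D^+(\Lambda)+(M-1)\eps$.
\end{remark}

\begin{corollary}\label{cor_line}
Every model set in $\R$ is universal.
\end{corollary}

\begin{proof}
For $\gamma\in\Gamma$ we have
\[
\Lambda(W)\setminus(\Lambda(W)\pm\gamma_1)=\Lambda\big(W\setminus(W\pm\gamma_2)\big).
\]
The density of this set tends to zero as $\gamma_2\to0$. Hence for every $\eps>0$ there is $\eta>0$ such that $\gamma_1$ is an $\eps$-period whenever $|\gamma_2|<\eta$.

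The second projection of $\Gamma$ is dense, so each of its points can be reached from $0$ within it by steps shorter than $\eta$. As this projection is injective, the vectors with $|\gamma_2|<\eta$ generate $\Gamma$. Thus $G_\eps$ contains the first projection of $\Gamma$, and it is dense for every $\eps>0$.

A compact set of measure less than $D(\Lambda(W))$ is contained in a finite union of compact intervals with the same property. An open set of measure greater than $D(\Lambda(W))$ contains a finite union of compact intervals with the same property. Once these intervals are fixed, we apply Theorem \ref{thm_main2} with $\eps$ small enough.
\end{proof}

\section{Model sets in higher dimensions}\label{sec_higher}

Let $\Gamma^*$ be the dual lattice, with points $\omega=(\omega_1,\omega_2)$, and put $\Gamma^\circ=\{(\omega_2,\omega_1):\omega\in\Gamma^*\}$. One projection of $\Gamma$ is injective exactly when the other projection of $\Gamma^*$ is dense, and the same holds with the two lattices exchanged. So $\Gamma^\circ\subset\R^m\times\R^d$ is admissible whenever $\Gamma$ is. Its model sets
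\[
\Lambda^\circ(K)=\{\omega_2:\ \omega\in\Gamma^*,\ \omega_1\in K\}
\]
have density $v|K|$. We say that a lattice has property (S) or (I) if all its model sets do.

\begin{lemma}\label{lem_dual}
Let $\Gamma$ be admissible. If $\Gamma^\circ$ has property (I), then $\Gamma$ has property (S). If $\Gamma^\circ$ has property (S), then $\Gamma$ has property (I).
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth, real, even function on $\R^m$, supported in the unit ball, with $\|\varphi\|_2=1$. Put $\varphi_\eta=\eta^{-m/2}\varphi(\cdot/\eta)$ and $\rho=\varphi*\varphi$. For $\psi\in C_c^\infty(\R^d)$, the Poisson summation formula gives
\begin{equation}\label{limit}
\sum_{\omega\in\Gamma^*}\psi(\omega_1)|\hat\varphi_\eta(\omega_2)|^2=v\sum_{\gamma\in\Gamma}\hat\psi(\gamma_1)\rho(\gamma_2/\eta)\longrightarrow v\int\psi,\qquad\eta\to0 .
\end{equation}
The limit follows by dominated convergence, since $\gamma_2\ne0$ for $\gamma\ne0$.

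We prove the first statement. Let $K$ be compact with $v|K|<|W|$. Choose a compact Jordan measurable neighbourhood $K'$ of $K$, and an open set $W'$ whose closure lies in the interior of $W$, such that $v|K'|<|W'|$. Then $\Lambda^\circ(K')$ is an interpolation set for $W'$. Suppose that $\hat f$ is smooth and supported in $K'$. By Poisson summation,
\[
\sum_{\gamma\in\Gamma}f(\gamma_1)\varphi_\eta(y-\gamma_2)=\frac1v\sum_{\omega\in\Gamma^*}\hat f(\omega_1)\hat\varphi_\eta(\omega_2)e(-\omega_2\cdot y).
\]
For small $\eta$ and $y\in W'$, only the terms with $\gamma_2\in W$ contribute on the left. Inequality \eqref{interp} extends to summable sequences, and it yields
\[
\sum_{\omega\in\Gamma^*}|\hat f(\omega_1)|^2|\hat\varphi_\eta(\omega_2)|^2\le C\sum_{\gamma_2,\gamma_2'\in W}f(\gamma_1)\overline{f(\gamma_1')}\,\rho\big((\gamma_2-\gamma_2')/\eta\big).
\]
As $\eta\to0$, the left side tends to $v\|f\|_2^2$ by \eqref{limit}, and the right side tends to $C\sum_{\Lambda(W)}|f|^2$. The resulting inequality extends to $PW_K$ by approximation, because restriction to a uniformly discrete set is bounded from $PW_{K'}$ to $\ell^2$.

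For the second statement, let $K$ be bounded and open with $v|K|>|W|$. Choose a compact Jordan measurable set $K'\subset K$, and a compact neighbourhood $W'$ of the closure of $W$, such that $v|K'|>|W'|$. Then $\Lambda^\circ(K')$ is a sampling set for $-W'$. Given finitely many coefficients $c_\gamma$ with $\gamma_2\in W$, put
\[
g=\sum c_\gamma\varphi_\eta(\cdot-\gamma_2),\qquad P(\xi)=\sum c_\gamma e(\gamma_1\cdot\xi).
\]
For small $\eta$ we have $\hat g\in PW_{-W'}$ and $\|g\|_2^2=\sum|c_\gamma|^2$. Since $\gamma\cdot\omega\in\Z$, we also have $\hat g(\omega_2)=\hat\varphi_\eta(\omega_2)P(\omega_1)$. Take $\chi\in C_c^\infty(K)$ with $0\le\chi\le1$ and $\chi=1$ on $K'$. By the sampling inequality and \eqref{limit},
\[
\sum|c_\gamma|^2\le C\sum_{\omega\in\Gamma^*}\chi(\omega_1)|P(\omega_1)|^2|\hat\varphi_\eta(\omega_2)|^2\longrightarrow Cv\int\chi|P|^2 .
\]
After complex conjugation, this is \eqref{interp}.
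\end{proof}

For generic lattices we need two published results. The first is Chebotarev's theorem: if $p$ is prime, then all minors of the matrix $(e(lr/p))_{l,r\in\Z/p\Z}$ are non-zero (see \cite{Tao}). The second is the equidistribution of Hecke points \cite{GM}. As $p\to\infty$ through the primes, the sublattices of $\Z^n$ of index $p$, rescaled to covolume $1$, become equidistributed among all lattices of covolume $1$.

Let $W\subset\R^m$ be bounded and open, let $K\subset\R^d$ be compact, and let both be Jordan measurable. Denote by $\mathcal O(W,K)$ the set of all lattices $\Gamma$, admissible or not, such that no non-zero bounded function with spectrum in $K$ vanishes on any of the sets
\begin{equation}\label{shifted}
\{\gamma_1+x:\ \gamma\in\Gamma,\ \gamma_2+y\in W\},\qquad(x,y)\in\R^d\times\R^m .
\end{equation}

\begin{lemma}\label{lem_generic}
The set $\mathcal O(W,K)$ is open, and its closure contains every admissible lattice with $v|K|<|W|$.
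\end{lemma}

\begin{proof}
Let $\Gamma_n\to\Gamma$ with $\Gamma_n\notin\mathcal O(W,K)$, and let $f_n$ and $(x_n,y_n)$ be the corresponding functions and shifts. After a translation we may assume that $\|f_n\|_\infty=1$ and $|f_n(0)|\ge1/2$. After reduction modulo $\Gamma_n$ we may assume that the shifts are bounded. Since $W$ is open, a subsequential limit shows that $\Gamma\notin\mathcal O(W,K)$. This proves the first claim.

Now let $\Gamma_0$ be admissible, of covolume $v$, with $v|K|<|W|$. Fix a compact Jordan measurable neighbourhood $K'$ of $K$ with $v|K'|<|W|$. By \cite{GM}, the lattice $\Gamma_0$ is a limit of lattices
\[
\Gamma=s\{(j,k)\in\Z^d\times\Z^m:\ w'\cdot j+w''\cdot k\equiv0\bmod p\},\qquad s^{d+m}p=v,
\]
where $p\to\infty$ is prime and $w',w''$ are integer vectors depending on $p$. We show that $\Gamma\in\mathcal O(W,K)$ for large $p$. Note that $w'\not\equiv0$ for large $p$, since otherwise $\Gamma$ would contain vectors of length $s\to0$.

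Suppose that a non-zero bounded $f$ with spectrum in $K$ vanishes on the set \eqref{shifted}. By translation we may take $x=0$. After multiplying $f$ by a suitable function, we may assume that it is a non-zero Schwartz function with spectrum in $K'$. Then $f(sj)=0$ whenever $w'\cdot j$ belongs to the set of residues
\[
R=\{-w''\cdot k\bmod p:\ sk+y\in W\}.
\]
Distinct $k$ give distinct residues for large $p$. Otherwise $\Gamma$ would contain a non-zero vector in $\{0\}\times(W-W)$, and in the limit the first projection of $\Gamma_0$ would not be injective. Thus $|R|=(1+o(1))|W|s^{-m}$, uniformly in $y$.

The lattice $s\{j:w'\cdot j\equiv0\}$ has dual
\[
H=s^{-1}(\Z^d+\Z w'/p).
\]
For $\omega\in H$, let $l(\omega)\in\Z/p\Z$ be the coefficient of $w'/p$. Poisson summation over the cosets on which $f$ vanishes gives
\begin{equation}\label{system}
\sum_{\omega\in H}\hat f(\xi+\omega)\,e(l(\omega)r/p)=0,\qquad r\in R,\quad\xi\in\R^d .
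\end{equation}
The lattice $H$ is the first projection of $\Gamma^*$, and the first projection of $\Gamma_0^*$ is dense. Hence the Voronoi cell of $H$ shrinks to a point as $p\to\infty$. The number of $\omega\in H$ with $\xi+\omega\in K'$ is therefore $(1+o(1))|K'|ps^d$, uniformly in $\xi$. For large $p$ this is less than $|R|$. These $\omega$ have distinct $l(\omega)$ as soon as $1/s>\diam K'$. By Chebotarev's theorem the system \eqref{system} has only the zero solution, so $f=0$. This contradiction proves the second claim.
\end{proof}

\proofof{thm_main1}
(i) The case $d=1$ is Corollary \ref{cor_line}. If $m=1$, then that corollary applies to $\Gamma^\circ$, and we use Lemma \ref{lem_dual}.

(ii) The admissible lattices form a residual set, since they are obtained by excluding countably many proper algebraic conditions on a basis. Consider the countably many pairs $(W_0,K_0)$, where $W_0$ is a finite union of open rational boxes and $K_0$ is a finite union of closed ones. By Lemma \ref{lem_generic}, for each pair the set
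\[
\mathcal O(W_0,K_0)\cup\{\Gamma:\ v|K_0|>|W_0|\}
\]
is open and dense. Let $\Gamma$ be an admissible lattice in the intersection of these sets.

Given a window $W$ and a compact set $K$ with $v|K|<|W|$, choose a pair such that $W_0\subset W$, the set $K_0$ is a neighbourhood of $K$, and $v|K_0|<|W_0|$. Then $\Gamma\in\mathcal O(W_0,K_0)$. The torus $\R^{d+m}/\Gamma$ is compact, so every weak limit of translates of $\Lambda(W)$ contains a set \eqref{shifted} with window $W_0$. By Lemma \ref{lem_compact}(i), $\Lambda(W)$ is a sampling set for $K$.

Thus (S) holds on a residual set of lattices, for all $d$ and $m$. The map $\Gamma\mapsto\Gamma^\circ$ is a homeomorphism, so by Lemma \ref{lem_dual} the same is true of (I).

(iii) Let $\Gamma$ be the product of admissible lattices in $\R\times\R$ and in $\R^{d-1}\times\R^{m-1}$. For any window, the first coordinates of the points of $\Lambda(W)$ lie in a uniformly discrete set $\Lambda_1\subset\R$. If we add one point to $\Lambda_1$, we obtain an interpolation set for a long interval, by Theorem \ref{thm_classical}. Hence some non-zero band-limited $f_1\in L^2(\R)$ vanishes on $\Lambda_1$. Take a non-zero $f_2\in L^2(\R^{d-1})$ with spectrum in a small ball. Then $f_1\otimes f_2$ vanishes on $\Lambda(W)$, and its spectrum has arbitrarily small measure. So (S) fails.
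\qed

\section{Functions with periodic support and spectrum}\label{sec_periodic}

After a dilation we may assume in Theorem \ref{thm_main3} that $b=1$. Then $\theta=1/a$ is irrational, and there are subsets $E$ and $F$ of $\T=\R/\Z$ such that
\[
X=\{x:\theta x\in E\},\qquad Y=\{\xi:\xi\bmod1\in F\},\qquad |E|=\delta(X),\quad|F|=\delta(Y).
\]

We define two orthogonal projections on $\ell^2(\Z)$. For $y\in\T$, let $P_E(y)$ be multiplication by the indicator of $\{j:y+j\theta\in E\}$. Let $Q_F$ be the projection onto sequences of the form $u(j)=\int_F g(\xi)e(j\xi)\,d\xi$.

We identify $f\in L^2(\R)$ with the family of sequences $(f(x+j))_{j\in\Z}$, where $0\le x<1$. Multiplication by $1_X$ then acts as $P_E(\theta x)$. The Fourier multiplier $1_Y$ acts as $Q_F$, because both are the same function of the unit translation.

\begin{lemma}\label{lem_closed}
If $E$ and $F$ are closed and $|E|+|F|<1$, then there is a constant $C$ such that $\|u\|\le C\|u-P_E(y)u\|$ for all $y\in\T$ and all $u$ in the range of $Q_F$.
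\end{lemma}

\begin{proof}
Choose $\eta>0$ and finite unions of closed arcs $E'\supset E+[-\eta,\eta]$ and $F'\supset F$ with $|E'|+|F'|<1$. By Weyl's theorem, the set $\Lambda=\{j\in\Z:j\theta\notin E'\}$ has density $1-|E'|$. Moreover, for any $\eps>0$, an integer $q$ is an $\eps$-period of $\Lambda$ once $q\theta$ is close enough to $0$ in $\T$. As in Corollary \ref{cor_line}, these integers generate $\Z$.

Lift $F'$ to a finite union of intervals $K\subset\R$ with $\diam K<1$. By Theorem \ref{thm_main2}(i) with $h=1$ and small $\eps$, the set $\Lambda$ is a sampling set for $K$. Each $u$ in the range of $Q_F$ is the restriction to $\Z$ of a function in $PW_K$ with the same norm. Hence
\[
\|u\|^2\le C^2\sum_{j\in\Lambda+q}|u(j)|^2
\]
for every integer $q$, with $C$ independent of $q$. Given $y$, choose $q$ such that $y+q\theta$ is within $\eta$ of $0$. Then $y+j\theta\notin E$ for all $j\in\Lambda+q$, and the claim follows.
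\end{proof}

\proofof{thm_main3}
Suppose first that $X$ and $Y$ are closed and $\delta(X)+\delta(Y)<1$. We square the inequality of Lemma \ref{lem_closed} and integrate over $x$. This gives $\|f\|_2\le C\|f\|_{L^2(\R\setminus X)}$ whenever $\hat f=0$ outside $Y$. For general $f$, we apply it to the function with Fourier transform $1_Y\hat f$, and \eqref{strong} follows from the triangle inequality.

Now let $E$ and $F$ be measurable. Let $S$ be the shift $(Su)(j)=u(j+1)$. The bounded measurable families of operators on $\ell^2(\Z)$ which satisfy $A(y+\theta)=SA(y)S^{-1}$ form a von Neumann algebra, the crossed product of $L^\infty(\T)$ by the rotation. It carries the faithful trace
\[
\operatorname{tr}A=\int_\T\langle A(y)\delta_0,\delta_0\rangle\,dy .
\]
It contains $P_E$ and $Q_F$, whose traces are $|E|$ and $|F|$. For projections $P$ and $Q$ in this algebra, write $P\wedge Q$ and $P\vee Q$ for the projections onto the intersection and the closed sum of their ranges. We use Kaplansky's formula (see \cite[Chapter V]{Takesaki}):
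\begin{equation}\label{kaplansky}
\operatorname{tr}(P\wedge Q)=\operatorname{tr}P+\operatorname{tr}Q-\operatorname{tr}(P\vee Q).
\end{equation}

Put $\Phi(E,F)=\operatorname{tr}(P_E\wedge Q_F)$. The set of $y$ with $P_E(y)\wedge Q_F\ne0$ is invariant under the rotation by $\theta$, so it has measure $0$ or $1$. The functions $f$ in the theorem are exactly those whose sequence at $x$ lies in the range of $P_E(\theta x)\wedge Q_F$ for almost every $x$. Therefore a non-zero $f$ exists if and only if $\Phi(E,F)>0$.

By \eqref{kaplansky}, $\Phi(E,F)\ge|E|+|F|-1$. This proves existence when $|E|+|F|>1$.

Suppose that $|E|+|F|\le1$, and let $\eta>0$. Choose closed sets $E'\subset E$ and $F'\subset F$ with
\[
|E'|+|F'|<1,\qquad |E\setminus E'|+|F\setminus F'|<\eta .
\]
Lemma \ref{lem_closed} gives $\Phi(E',F')=0$. Since $P_{E'}\vee Q_{F'}\le P_E\vee Q_F$, formula \eqref{kaplansky} gives
\[
\Phi(E,F)\le\Phi(E',F')+|E\setminus E'|+|F\setminus F'|<\eta .
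\]
As $\eta$ is arbitrary, $\Phi(E,F)=0$, and no such $f$ exists.
\qed

\end{document}
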